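\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pps}[thm]{Proposition}
\newtheorem{csq}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\frk}[1]{\mathfrak{#1}}

\title[Kanai's conjecture without pinching]{Kanai's conjecture for frame flows in dimension four and in dimensions not divisible by four}
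\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed negatively curved manifold of dimension $n\ge 3$. Kanai conjectured that $M$ is locally symmetric as soon as the stable, unstable and flow directions of its frame flow span a $\CC^1$ distribution. We prove this for $n=4$ and for every $n$ not divisible by $4$, with no pinching or ergodicity assumption: $M$ is real or complex hyperbolic. In the remaining dimensions we prove it when the frame flow is ergodic and, for $n\neq 8$, when $M$ is K\"ahler with ergodic unitary frame flow.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}

Let $M$ be a closed Riemannian manifold of dimension $n\geq3$ with negative sectional curvature. The stable and unstable bundles $E_s,E_u$ of the geodesic flow $\phi_t$ on $SM$ are usually not smooth. When they are, $M$ is locally symmetric, by work of Benoist--Foulon--Labourie \cite{BFL} and Besson--Courtois--Gallot \cite{BCG}.

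Parallel transport lifts $\phi_t$ to the frame flow on the principal $\SO(n-1)$-bundle $FM\to SM$. This flow is partially hyperbolic, and
$$\HH=\R X^{FM}\oplus E_s^{FM}\oplus E_u^{FM}$$
is the horizontal distribution of a continuous connection, the \emph{dynamical connection}. It is smooth if $M$ is locally symmetric. Kanai \cite{Kan} proposed a strong converse.

\begin{conj}[Kanai]\label{conj}
If $\HH$ is $\CC^1$, then $M$ is locally symmetric.
\end{conj}

Kanai treated strictly $1/4$-pinched $3$-manifolds with $\HH$ of class $\CC^2$. Beaufort \cite[Theorem 1.2]{Bea} considered $\delta$-pinched manifolds, $\delta>1/4$, with $\HH$ of class $\CC^{1/\sqrt\delta}$. He proved that they are real hyperbolic if $n$ is odd, or if the frame flow is ergodic and $n\neq4,8$. For ergodic frame flows in dimensions $4$ and $8$, he left open the possibility that $\HH$ is integrable. Criteria for ergodicity under pinching are given in \cite{CLMS,ZZ}.

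Strict $1/4$-pinching provides the holonomies on $E_u$ used in \cite{Bea}. However, like ergodicity, it excludes all locally symmetric spaces of nonconstant curvature, so it removes part of the content of the conjecture.

\subsection{Main result}

\begin{thm}\label{main}
Let $M$ be a closed manifold of negative sectional curvature and dimension $n\ge3$. Assume that $\HH$ is $\CC^1$.
\begin{enumerate}
\item If $n=4$ or $n\equiv2\pmod 4$, then $M$ is homothetic to a real or complex hyperbolic manifold.
\item If $n$ is odd, or if the frame flow is ergodic, then $M$ is homothetic to a real hyperbolic manifold.
\item If $M$ is K\"ahler, $n\ne8$, and the unitary frame flow is ergodic, then $M$ is homothetic to a complex hyperbolic manifold.
\end{enumerate}
In particular, Conjecture \ref{conj} holds for $n=4$ and whenever $4$ does not divide $n$.
\end{thm}

Item (2) contains \cite[Theorem 1.2]{Bea} and shows that its integrable alternative does not occur. Most of the paper is devoted to item (1), where complex hyperbolic geometry has to be recovered without being given a complex structure, a dominated splitting or a homotopy type. For comparison, the dynamical characterizations in \cite{But2} and \cite{CNS} start from a manifold homotopy equivalent to a locally symmetric one, or from a perturbation of it.

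\subsection{Generalization}

Two steps of the proof are not specific to the frame flow. Let $\lambda$ be the Liouville form, $\omega=d\lambda$, and $\iota(v)=-v$ the flip. A form $\zeta$ on $SM$ is \emph{odd} if $\iota^*\zeta=-\zeta$.

\begin{thm}\label{odd}
If $n\geq4$, every continuous, closed, odd, flow-invariant $2$-form on $SM$ is a constant multiple of $\omega$.
\end{thm}

Hamenst\"adt \cite{Ham} obtained results of this kind when $E_s,E_u$ are $\CC^1$. The analogous question for Anosov symplectomorphisms is studied in \cite{GRH}.

Now let $P\to SM$ be a smooth principal extension of $\phi_t$ with compact group, whose dynamical connection $\Theta$ is $\CC^1$, with curvature $\Omega$. As in \cite{Bea}, the \emph{curvature morphism} $F:\Ad P\to\End(E_u)$ is defined, using an invariant inner product, by
$$\langle\Omega(x,y),a\rangle=\omega(F(a)x,y),\qquad x\in E_u,\ y\in E_s.$$

\begin{df}
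Let $E_u=D_u\oplus Z_u$ be a continuous invariant splitting with $Z_u$ of rank one. Let $D_s,Z_s\subset E_s$ be the $\omega$-annihilators of $Z_u,D_u$ respectively. The splitting is \emph{adapted} to $P$ if:
\begin{enumerate}
\item[(A1)] $D_u$ carries a continuous invariant conformal structure;
\item[(A2)] the flip sends $D_u$ to $D_s$ and $Z_u$ to $Z_s$;
\item[(A3)] every $F(a)$ preserves $D_u$ and kills $Z_u$, and some $F(a)$ is invertible on $D_u$;
\item[(A4)] every nonzero continuous invariant section of $\Lambda^2D_u^*\otimes Z_u$ is nondegenerate at some point.
\end{enumerate}
\end{df}

\begin{thm}\label{gen}
If $n\ge4$ and such an extension $P$ has an adapted splitting, then $M$ is homothetic to a complex hyperbolic manifold.
\end{thm}

\subsection{Strategy of proof}

From \cite{Kan,Bea} we take the idea of producing structures on $E_u$ from $F$ and from the topology of spheres. In place of holonomies on $E_u$ we use the local closedness of algebraic orbits, as is customary in Zimmer's theory \cite{Zim}. A Chern--Simons formula shows that $F\neq0$. It then follows that $E_u$ is conformal or has an adapted splitting.

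In the second case, let $\kappa$ be the ratio of the exponents of $Z_u$ and $D_u$ on a closed geodesic. We find closed geodesics with $1<\kappa<2+\varepsilon$. Near one of them we expand the unstable plaques asymptotically, and deduce that $D_u$, and then $\Theta$, is smooth along one leaf. Smoothness spreads from one leaf to all of them. Finally, Theorem \ref{odd} forces a certain smooth $3$-form to be nonzero, and this form determines $E_s$ and $E_u$. Jets of plaques along a leaf also underlie Tsujii's templates \cite{Tsu} and the recent preprint \cite{OAI} on Katok's entropy conjecture. We use no result from these two papers.

\subsection{Possible generalizations}

We do not settle the conjecture for $n=8,12,16,\dots$ without an ergodicity assumption. In these dimensions the complement $Z_u$ of the conformal block may have higher rank, as in quaternionic hyperbolic space. Its exponents could then lie on both sides of the exponent of $D_u$, which Section \ref{sec:gen} does not cover.

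\subsection{Organization of the paper}

Section \ref{sec:back} collects background material. Section \ref{sec:hol} contains the dynamical tools and the proof of Theorem \ref{odd}. Section \ref{sec:curv} concerns the curvature of the frame flow. Theorem \ref{main} is deduced from Theorem \ref{gen} in Section \ref{sec:main}, and Theorem \ref{gen} is proved in Section \ref{sec:gen}.

\medskip
\noindent\textbf{Conventions and notations.} We put $m=n-1$. Smooth means $\CC^\infty$, and invariant means flow-invariant. The manifold $M$ is smooth and connected. We pass to finite covers when convenient, and assume $M$ oriented. Continuous forms are differentiated as distributions. The \emph{rate} of a sequence $(z_j)$ is $\limsup\|z_j\|^{1/j}$.

\section{Background}\label{sec:back}

\subsection{Geodesic flows in negative curvature}

We use the standard theory of Anosov flows \cite{FH}. The geodesic flow is mixing and has the specification property, and periodic measures are dense among invariant probability measures \cite{Sig}. Its stable and unstable leaves are uniformly smooth. By Journ\'e's theorem \cite{Jou}, an invariant section of a smooth extension is smooth if it is uniformly smooth along the stable and the unstable leaves.

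Let $X$ be the generator of $\phi_t$. A continuous invariant $2$-form $\zeta$ kills $X$ and vanishes on $E_u\times E_u$ and $E_s\times E_s$. On $E_u\times E_s$ it equals $\omega(F\cdot,\cdot)$ for an invariant endomorphism $F$ of $E_u$. The characteristic polynomial of $F$ is constant by transitivity, and
\begin{equation}\label{det}
(\omega+t\zeta)^m=\det(1+tF)\,\omega^m.
\end{equation}

We rely on two known rigidity results.

\begin{thm}\label{known}
Let $n\ge3$.
\begin{enumerate}
\item If $E_u$ carries a continuous invariant conformal structure, then $M$ has constant curvature \textup{(\cite{Yue,Sad}; see also \cite[Theorem 1.1]{But1})}.
\item If $E_s$ and $E_u$ are smooth, then $M$ is locally symmetric \textup{\cite{BFL,BCG}}.
\end{enumerate}
\end{thm}

\subsection{Extensions of flows}\label{sec:ext}

The dynamical connection of a smooth compact principal extension is invariant. It is flat and uniformly smooth along the weak stable and weak unstable leaves. If it is $\CC^1$, its curvature is continuous, invariant, and determined by its values on $E_u\times E_s$ \cite[\S\S3.3, 4.1]{Bea}.

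The bundle $FM$ is the frame bundle of $\NN\to SM$, where $\NN_v=v^\perp$. The identification $\NN_{-v}=\NN_v$ conjugates the frame flow to its inverse, so the flip preserves the dynamical connection of $\NN$. There are a closed subgroup $H\subset\SO(m)$ and a smooth invariant $H$-reduction $Q\subset FM$, tangent to $\HH$, on which the frame flow is ergodic \cite{Bri,Lef}.

\subsection{Reductions of the frame bundle of the spheres}

On a fiber $S_xM\cong S^m$, both $\NN$ and $E_u$ are isomorphic to $TS^m$. Recall that $S^m$ is parallelizable only for $m=1,3,7$.

\begin{thm}\label{top}
\begin{enumerate}
\item If $m\geq4$ is even and $FS^m$ reduces to a connected semisimple group $K\subset\SO(m)$, then $K=\SO(m)$, or $m=6$ and $K=\SU(3)$ \textup{\cite{Leo}}.
\item If $m\equiv1\pmod4$, then $TS^m$ has no subbundle of rank $r$ with $2\le r\le m-2$ \textup{\cite[\S27]{Ste}}.
\end{enumerate}
\end{thm}

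The next lemma uses the classical $Sq^2$ obstruction to vector fields on spheres. Reductions to classical simple groups are classified in \cite{CC}.

\begin{lem}\label{sq}
Let $m\equiv1\pmod 4$, $m\ge5$. If $FS^m$ reduces to a connected semisimple group $K\subset \SO(m)$, then its Lie algebra has a simple ideal in the list
\begin{equation}\label{list}
\begin{gathered}
\frk{so}(l)\quad (2l>m),\qquad \frk{su}(l)\quad (m=2l+1,\ l\ge5),\\
\frk{sp}(l)\quad (m=4l+1,\ l\ge3).
\end{gathered}
\end{equation}
\end{lem}

\begin{proof}
Cohomology is taken modulo $2$. The cohomology algebra of a simply connected compact simple group is generated in odd degrees. The largest degree of a generator is $2l-1$ for $\SU(l)$, $4l-1$ for $\Sp(l)$, at most $2l-3$ for $\Spin(l)$, and $5,23,23,27,29$ for $G_2,F_4,E_6,E_7,E_8$ \cite{MT}.

The Stiefel manifold $V=\SO(m)/\SO(m-2)$ has the cell structure $S^{m-2}\cup_2e^{m-1}\cup e^{2m-3}$. So $\pi_{m-1}(V)=\mathbb Z/2$ is generated by the Hopf map on the bottom cell. By Theorem \ref{top}(2), the clutching class of $TS^m$ has nonzero image in $\pi_{m-1}(V)$. Hence there are a simple factor $G$ of the universal cover of $K$ and a map $g:S^{m-1}\to G$ whose composite with $h:G\to V$ is essential.

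Let $x$ generate $H^{m-2}(V)$. In the mapping cone of $hg$, the class $Sq^2x$ is that of the attached $m$-cell. In the mapping cone of $g$, the class of the attached cell is nonzero, because $H^{m-1}(G)$ consists of decomposable classes and is killed by $g^*$. By naturality, $h^*x\ne0$.

The pullback of $x$ to $\SO(m)$ is the suspension of $w_{m-1}$, so $h^*x$ is primitive. A nonzero primitive class of odd degree is indecomposable. Thus $H^*(G)$ has a generator of degree $m-2$. Moreover $G$ has a nontrivial real representation of dimension $m$. The least dimension of such a representation is $2l$ for $\SU(l)$ ($l\neq2,4$), $4l$ for $\Sp(l)$ ($l\ge3$), and $7,26,54,112,248$ for the exceptional groups. As $m\equiv1\pmod4$, only \eqref{list} remains.
\end{proof}

\begin{lem}\label{rep}
Let $m\geq 3$, and let $\frk s$ be a simple algebra from \eqref{list}, or $\frk{su}(3)$ with $m=6$. Let $(W,\rho)$ be a nontrivial irreducible real representation of $\frk s$ with $\dim W\le m$.
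\begin{enumerate}
\item We have $\dim W>m/2$, and $W\not\cong\frk s$ unless $\frk s=\frk{so}(3)$.
\item Every equivariant linear map $\frk s\to\End(W)$ is $C\rho$ for some $C\in\End_{\frk s}(W)$.
\item If $\dim W$ is even, some $\rho(a)$ is invertible.
\end{enumerate}
\end{lem}

\begin{proof}
By the dimension formula, $W$ is a standard representation, a spin or half-spin representation, or the $5$-dimensional representation of $\frk{so}(3)$. This gives (1). Those of even dimension have no zero weight, which gives (3). For an irreducible summand $V$ of $W\otimes\mathbb C$, the adjoint representation occurs once in $V\otimes V^*$. If $V\not\cong V^*$, it does not occur in $V\otimes V$, on which the center of the simply connected group acts nontrivially. This gives (2).
\end{proof}

\section{Invariant sections and dynamical holonomies}\label{sec:hol}

All statements about unstable leaves have stable counterparts.

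\subsection{Smoothness along the leaves}

\begin{lem}\label{spread}
Let $\sigma$ be a continuous invariant section of a smooth fiber bundle over $SM$ carrying a smooth lift of $\phi_t$. If $\sigma$ is smooth along a nonempty open subset $U$ of one unstable leaf, it is uniformly smooth along all unstable leaves.
\end{lem}

\begin{proof}
Fix a large $T$. In uniform leaf charts centered at $v$ and fiber charts centered at $\sigma(v)$, the section is a map $u_v$ on a small ball $B$, and
$$u_{\phi_Tv}(x)=G_v\big(x,u_v(g_v(x))\big).$$
Here $G_v,g_v$ are bounded in every $\CC^r$, $g_v(0)=0$ and $\|dg_v\|\le1/2$.

Differentiate $r$ times. The term containing $d^ru_v$ is at most $C2^{-r}\|d^ru_v\|$, with $C$ independent of $r$. The other terms are bounded multiples of products of lower derivatives, of total order at most $r$. By interpolation, their sum is at most $C_r\|u_v\|^{1/r}\|d^ru_v\|+C_{r,B}$. Take $r$ large, and then $B$ small, so that $\|u_v\|$ is uniformly small. We obtain
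$$\|d^ru_{\phi_Tv}\|\le\tfrac12\|d^ru_v\|+C_{r,B}$$
whenever $u_v$ is smooth.

By mixing and local product structure, some $v\in U$ has a dense forward $\phi_T$-orbit. For large $j$, the maps $u_{\phi_{jT}v}$ are smooth and bounded in $\CC^r$. The Arzel\`a--Ascoli theorem now gives a $\CC^{r-1}$ bound on every leaf.
\end{proof}

\subsection{Plaques near a periodic orbit}\label{sec:per}

Let $p$ be periodic, $\Sigma$ a local section at $p$, and $f$ the return map. We identify $T\Sigma$ with $E_u\oplus E_s$ along $X$. The weak leaves cut $\Sigma$ in \emph{plaques}. Choose coordinates $(x,y)$ in which the unstable plaque $L$ of $p$ is a small closed ball in $\{y=0\}$ and the stable plaque $L'$ lies in $\{x=0\}$. Let $\tau<1$ be the spectral radius of $df^{-1}$ on $T_pL$.

A smooth linear lift of $f|_L$ acts on sections by an operator
$$\TT z(x)=A(x)z(f^{-1}x).$$
Sections with zero $r$-jet at $0$ form an invariant subspace of finite codimension in $\CC^r(L)$, on which the spectral radius of $\TT$ is $O(\tau^r)$. So, given $\varepsilon>0$ and $r$ large, $\CC^r(L)$ is the sum of a finite-dimensional invariant space and a closed invariant space on which $\TT$ has spectral radius less than $\varepsilon$.

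\begin{lem}\label{lim}
\begin{enumerate}
\item If $z$ is smooth and $\TT^jz$ converges pointwise, the limit is smooth. The same holds for affine lifts.
\item Suppose that the positive powers of $A(0)$ are bounded. If $\sigma$ is continuous and $A(0)\sigma(0)=\sigma(0)$, then $\TT^j\sigma$ converges to a smooth section with value $\sigma(0)$ at $0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The sequence approaches a finite-dimensional subspace of $\CC^r(L)$, which is closed under pointwise limits. An affine lift becomes linear after adding a constant coordinate.

(2) The products $A(x)\cdots A(f^{-j}x)$ are uniformly bounded, as $A(f^{-j}x)-A(0)$ is summable. Let $z$ be the constant $\sigma(0)$. Since $\TT z-z$ is Lipschitz and vanishes at $0$, the sequence $\TT^jz$ converges. Also $\TT^j(\sigma-z)\to0$. Now apply (1).
\end{proof}

\begin{csq}\label{par}
Let $P$ be a smooth compact principal extension of $\phi_t$. Continuous invariant sections of its associated vector bundles are smooth and parallel for the dynamical connection.
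\end{csq}

\begin{proof}
Smoothness follows from Lemmas \ref{lim}(2) and \ref{spread} and Journ\'e's theorem. The covariant derivative is a bounded invariant $1$-form killing $X$, so it is zero.
\end{proof}

Next, let $\hat f$ be a smooth local diffeomorphism of $\R^m\times\R^d$ that preserves $\R^m\times\{0\}$ and restricts there to $f|_L$. Let $\TT$ be the operator defined by its normal derivative. Assume that $A(0)$ has spectral radius $\nu\le1$. Let $z_j:L\to\R^d$ be maps, bounded in every $\CC^r$ and tending uniformly to $0$, such that $\hat f(\operatorname{graph}z_j)\supset\operatorname{graph}z_{j+1}$. By interpolation, the rate of $(z_j)$ is the same in every $\CC^r$.

\begin{lem}\label{exp}
\begin{enumerate}
\item If $(z_j)$ has rate at most $\varepsilon<1$, then for every $\varepsilon'>\varepsilon^2$ there is a finite expansion
$$z_j=\sum_{|\mu|>\varepsilon',\ i\geq0}\mu^jj^i\,e_{\mu,i}+O(\varepsilon'^j)$$
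in every $\CC^r$, apart from a discrete set of values of $\varepsilon'$. The \emph{coefficient} $e_{\mu,i}$ is a smooth complex generalized eigenvector of $\TT$ for $\mu$.
\item A sum of smooth generalized eigenvectors with $|\mu|>\tau\nu$ is zero if it vanishes at $0$.
\item If $(z_j(0))$ has rate at most $\varepsilon$, with $\tau\nu\le\varepsilon<1$, then so does $(z_j)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Taylor's formula and interpolation, $r_j=z_{j+1}-\TT z_j$ has rate at most $\varepsilon^2$ in every $\CC^r$. Take $r$ large and split the spectrum at a modulus $\varepsilon'$ which is not that of an eigenvalue. The inner component of $z_j$ is $O(\varepsilon'^j)$. In the finite-dimensional outer space,
$$z_j=\TT^j\Big(z_0+\sum_{i\ge0}\TT^{-i-1}r_i\Big)+O(\varepsilon'^j).$$
The coefficients are unique, so they do not depend on $r$.

(2) If $e$ is Lipschitz and $e(0)=0$, then $\sup|\TT^je|$ has rate at most $\tau\nu$.

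(3) Follow a point of the graph of $z_j$ backwards to the graph of $z_i$, with $i=\lfloor j/2\rfloor$. Its $x$-coordinate is then exponentially small in $j$. So is its normal coordinate, since $z_i(0)$ is exponentially small and $z_i$ is uniformly Lipschitz. As $\nu\le1$, the normal coordinate grows by a factor at most $e^{o(j)}$ on the way back. Thus $(z_j)$ has a rate $\varepsilon_0<1$. If $\varepsilon_0>\varepsilon$, then (1) gives a nonzero coefficient with $|\mu|=\varepsilon_0$. It vanishes at $0$, contradicting (2).
\end{proof}

We will repeatedly use that, if a finite sum $\sum\mu^jj^ic_{\mu,i}$ has rate at most $\varepsilon$, then $c_{\mu,i}=0$ for $|\mu|>\varepsilon$.

\subsection{Rectangles}\label{sec:rect}

Let $\xi,\xi',\eta,\eta'\in\partial\widetilde M$, with $\{\xi,\xi'\}\cap\{\eta,\eta'\}=\emptyset$. A \emph{rectangle} is a loop in $S\widetilde M$ that joins the four geodesics from $\{\eta,\eta'\}$ to $\{\xi,\xi'\}$ by paths in weak leaves.

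Suppose that two adjacent sides are a strong unstable and a strong stable arc of length $O(r)$, represented by vectors $x\in E_u$ and $y\in E_s$. By uniform continuity of the splitting, the loop can be taken $\CC^1$-close at scale $r$ to the parallelogram on $x,y$. So, if $\beta$ and $d\beta$ are continuous, Stokes' formula gives
\begin{equation}\label{rect}
\oint\beta=d\beta(x,y)+o(r^2),
\end{equation}
uniformly as $r\to0$.

For a $\CC^1$ dynamical connection, let $h(\xi,\xi';\eta,\eta')$ be the bi-invariant distance from the holonomy of the rectangle to the identity. It depends only on the four points, is continuous and $\pi_1(M)$-invariant, and satisfies the triangle inequality in each pair. In the situation above,
\begin{equation}\label{rect2}
h(\xi,\xi';\eta,\eta')=|\Omega(x,y)|+o(r^2).
\end{equation}

\begin{proof}[Proof of Theorem \ref{odd}]
Let $\zeta$ be such a form. For $n\geq4$ we have $H^2(SM;\R)=H^2(M;\R)$, on which the flip acts trivially. So $\zeta=d\beta$, and by Hodge theory we may take $\beta$ H\"older and odd.

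Let $\gamma\in\pi_1(M)$ be nontrivial, with fixed points $\gamma^\pm$, and let $c$ be the mean of $\beta(X)$ on its closed geodesic. We claim that $\zeta-c\omega$ is degenerate on $\ker\lambda$. Suppose not, and put $\beta'=\beta-c\lambda$. This form has zero integral on the closed geodesic and, being odd, on its reverse. It therefore has $\gamma$-invariant primitives $b_\pm$ on the weak unstable leaves with backward endpoints $\gamma^\pm$. For $\xi\ne\gamma^\pm$, choose $w_\pm$ in these leaves with forward endpoint $\xi$, and set
$$g(\xi)=b_-(w_-)+\int_{w_-}^{w_+}\beta'-b_+(w_+),$$
integrating in the weak stable leaf of $\xi$. The function $g$ is well defined, continuous and $\gamma$-invariant. As $\gamma$ acts cocompactly on $\partial\widetilde M\setminus\{\gamma^\pm\}$, it attains its maximum at some $\xi$.

Take $w_\pm$ on the same strong stable leaf, and flow them until their distance $r$ is small. Move $w_-$ along its unstable leaf by a vector $x$ of length $r$, and let $\xi'$ be the new endpoint. By \eqref{rect},
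$$g(\xi')-g(\xi)=\pm(\zeta-c\omega)(x,y)+o(r^2),\qquad |y|=r.$$
This is positive for a suitable $x$, a contradiction which proves the claim.

By \eqref{det}, the periodic means of $\beta(X)$ thus take finitely many values. They are dense in the interval of its means under invariant measures, so they all equal one number $c$. By Liv\v sic's theorem, $\beta'(X)=Xu$ with $u$ continuous. Along a flow segment, $\int\beta'$ is the increment of $u$. The same holds along strong stable and unstable arcs, since the difference is unchanged by the flow and tends to zero as the arc shrinks. So $\oint\beta'=0$ on rectangles, and \eqref{rect} gives $\zeta=c\omega$.
\end{proof}

\section{The curvature morphism}\label{sec:curv}

In this section and the next, $P=FM$ and $\HH$ is $\CC^1$. Let $\frk h$ be the Lie algebra of the group $H$ of \S\ref{sec:ext}.

\subsection{Equivariance}

Consider finitely many continuous invariant tensors built from $\NN$ and $E_u$, among them $F$. Reading them in a frame of $Q$ and a linear frame of $E_u$ gives a continuous $H\times\GL_m(\R)$-equivariant map $\Psi$ to a finite-dimensional vector space.

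\begin{lem}\label{orbit}
Over an open dense subset of $SM$, whose points we call \emph{generic}, $\Psi$ takes values in a single $\GL_m(\R)$-orbit. At a generic point $v$, given a frame in $Q_v$, there is a representation $\rho:[\frk h,\frk h]\to\End(E_u|_v)$ such that the joint action on $\NN_v$ and $E_u|_v$ annihilates the tensors. In particular,
\begin{equation}\label{equi}
[\rho(b),F(a)]=F([b,a]).
\end{equation}
\end{lem}

\begin{proof}
Above a dense orbit of the flow on $Q$, the map $\Psi$ takes values in one $\GL_m(\R)$-orbit $\mathcal O$. Since $\mathcal O$ is open in its closure, $\Psi^{-1}(\mathcal O)$ is open and dense. So is $\Psi^{-1}(h\mathcal O)$ for $h\in H$, whence $h\mathcal O=\mathcal O$. The stabilizer in $H\times\GL_m(\R)$ of a point of $\mathcal O$ therefore surjects onto $H$. By Levi's theorem, $[\frk h,\frk h]$ lifts to its Lie algebra.
\end{proof}

The span $\frk d=(\ker F)^\perp$ of the values of $\Omega$ is thus the same $H$-invariant ideal of $\frk h$ at all generic points. By continuity, $\Omega$ takes values in $\frk d$ on all of $Q$. Put $\frk k=[\frk d,\frk d]$. Both $\frk d$ and $\frk k$ define smooth, parallel, flip-invariant subbundles of $\frk{so}(\NN)$. As $F$ is injective on $\frk d$, \eqref{equi} shows that $\rho$ is faithful on $\frk k$.

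Since $\iota^*\Omega=\Omega$ and $\iota^*\omega=-\omega$, we also have:
\begin{equation}\label{flip}
\text{the family }(F_{-v}(a))_a\text{ is conjugate to }(-F_v(a)^T)_a.
\end{equation}

\subsection{A positivity formula}

Let $\sigma_2$ denote the second elementary symmetric function of the eigenvalues.

\begin{pps}\label{cs}
If $(a_i)$ is an orthonormal basis of $\frk{so}(\NN_v)$, then $\sum_i\sigma_2(F(a_i))$ is a positive constant. In particular $\frk d\ne0$, and $\HH$ is not integrable.
\end{pps}

\begin{proof}
The sum is a continuous invariant function, hence a constant $\sigma$. The pullback of $TM$ to $SM$ is $\R v\oplus\NN$. It carries the pulled back Levi-Civita connection $\nabla$, with curvature $R$. It also carries the sum $\nabla+A$ of the trivial connection on $\R v$ and the dynamical connection, with curvature $\Omega$. The form $A$ is $\CC^1$, skew-symmetric, and $A(X)=0$.

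Describe vectors $Y\in\ker\lambda$ by Jacobi data $(J,J')$, with $J''=-R_vJ$ and $R_v=R(\cdot,v)v$. Write $A(Y)=C(J)+B(J')$. For an invariant field $Y$ along an orbit, $\Omega(X,Y)=0$ reads $(A(Y))'=-R(v,J)$. Hence $C=-B'$ and
\begin{equation}\label{jac}
B''+B\circ R_v=R(v,\cdot).
\end{equation}
Moreover $B(w)v=-w$, because $v$ is parallel for $\nabla+A$. So $B\neq0$.

The Chern--Simons form
$$S=\langle A\wedge(R+\Omega)\rangle-\tfrac13\langle A\wedge(A\wedge A)\rangle$$
satisfies $dS=\langle\Omega\wedge\Omega\rangle-\langle R\wedge R\rangle$, by $\CC^1$ approximation of $A$. The top-degree form $\langle R\wedge R\rangle\wedge\lambda\wedge\omega^{m-2}$ is zero: $R$ and $\lambda$ kill vertical vectors, and $\omega^{m-2}$ absorbs at most $m-2$ of the $m$ vertical directions. Therefore
$$\int\langle\Omega\wedge\Omega\rangle\wedge\lambda\wedge\omega^{m-2}=\int S\wedge\omega^{m-1}=-\int\lambda\wedge\langle A\wedge i_XR\rangle\wedge\omega^{m-1}.$$

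Let $d\mathrm{vol}=\lambda\wedge\omega^m$. By \eqref{det}, the left side is $\frac{2}{m(m-1)}\int\sigma\,d\mathrm{vol}$. Since $\omega(Y_1,Y_2)=\langle J_1',J_2\rangle-\langle J_2',J_1\rangle$, the right side is $-\frac1m\int\langle B,R(v,\cdot)\rangle\,d\mathrm{vol}$. Inserting \eqref{jac} and integrating by parts along the flow gives
$$\int\sigma\,d\mathrm{vol}=\frac{m-1}2\int\big(|B'|^2-\langle B\circ R_v,B\rangle\big)\,d\mathrm{vol}.$$
This is positive because $R_v$ is negative definite.
\end{proof}

\section{Proof of the main result}\label{sec:main}

We show that either $E_u$ has a continuous invariant conformal structure, or some extension has an adapted splitting. Under the hypotheses of item (2), only the first case will occur. Theorem \ref{main} then follows from Theorems \ref{known}(1) and \ref{gen}, since a K\"ahler manifold of dimension $n\ge4$ cannot have constant negative curvature.

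\subsection{Preparatory phase}

Let $m\ge3$. The clutching class of $Q|_{S_xM}$ lies in $\pi_{m-1}(H)$, so it has one component for each simple ideal of $\frk h$. If that ideal is not in $\frk d$, the corresponding bundle with adjoint group is flat over the sphere, and the component vanishes. Thus $FS^m$ reduces to the connected group with Lie algebra $\frk k$.

Under the hypotheses of Theorem \ref{main}, it follows that $\frk k$ has a simple ideal $\frk s$ as in Lemma \ref{rep}, unless $m=3$ and $\dim\frk d=1$. Indeed:
\begin{itemize}
\item for $m$ even, this is Theorem \ref{top}(1);
\item for $m\equiv1\pmod4$, it is Lemma \ref{sq};
\item for $m=3$, or for an ergodic frame flow with $m$ odd, it follows from $\frk d\ne0$;
\item in item (3) with $n\geq12$, we have $\frk h=\frk u(l)$ with $m=2l+1$, and $\frk k=\frk{su}(l)$ because $S^m$ is not parallelizable.
\end{itemize}

\subsection{Abelian case}

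Suppose that $m=2$. Then $\Omega$ is a real $2$-form, $F$ is a single endomorphism, and $\det F>0$ by Proposition \ref{cs}. Write $\Omega=\Omega_0+d\beta$, where $\Omega_0$ is the curvature of the projection of $\nabla$ to $\NN$ and $\beta(X)=0$. The form $\Omega_0$ has no mixed horizontal-vertical component, so $\lambda\wedge\Omega_0\wedge\omega=0$. Also $\int\lambda\wedge d\beta\wedge\omega=\int\beta\wedge\omega^2=0$. By \eqref{det}, $\tr F=0$. A multiple of $F$ is thus an invariant complex structure on the plane bundle $E_u$, which is conformal.

Suppose that $m=3$ and $\dim\frk d=1$. After passing to a double cover, $\frk d$ is spanned by $a=*(v\wedge e(v))$, where $e$ is a parallel unit section of $\NN$. Flip invariance gives $e(-v)=\pm e(v)$. On a fiber, $e:S^3\to S^3$ is homotopic to the identity, since $e(v)\perp v$. Even maps have even degree, so $e$ is odd and $a$ is even.

By \eqref{flip}, the spectrum of $F(a)$ is symmetric about $0$. By Proposition \ref{cs}, it is $\{0,\pm ic\}$ with $c>0$. The splitting $E_u=\operatorname{im}F(a)\oplus\ker F(a)$ is then adapted to $FM$, with (A4) automatic in rank two.

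\subsection{Nonabelian case}

Fix a generic point $v$. By Lemma \ref{rep}(1), $\rho(\frk s)$ splits $E_u|_v=W\oplus U$, with $W$ irreducible, $\dim W>m/2$ and $U$ trivial. Let $\mathcal A$ be the unital algebra generated by $F(\frk k)$. In the first two steps we show that the $\mathcal A$-module $E_u|_v$ has a simple direct summand $D$ of dimension greater than $m/2$.

\medskip
\textbf{Step 1:} The case where $W\not\cong\frk s$ or $U=0$.

By \eqref{equi} and Schur's lemma, $F(\frk s)$ preserves $W$ and kills $U$. On $W$ it equals $C\rho$ with $C$ invertible, by Lemma \ref{rep}(2). Taking commutators, $\mathcal A$ contains $C^i\rho(\frk s)$ for all $i\ge1$, hence $\rho(\frk s)$. The images under $F$ of the other ideals of $\frk k$ commute with $\rho(\frk s)$, so they preserve $W$ and $U$. We take $D=W$.

\medskip
\textbf{Step 2:} The case where $W\cong\frk s=\frk{so}(3)$ and $U\neq0$.

Here $\dim U\le2$, so the commutant of $\rho(\frk s)$ contains no compact simple Lie algebra. Thus $\frk k=\frk s$, and $m=5$ by Theorem \ref{top}(1). Identify $\frk s$ and $W$ with $(\R^3,\times)$. By \eqref{equi} there are $c\in\R$, $\mu\in U^*$ and $\nu\in U$, not all zero, with
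$$F(a)(w,u)=\big(c\,a\times w+\mu(u)a,\ \langle a,w\rangle\nu\big).$$
Put $t=\mu(\nu)$. The sum $\sum_iF(a_i)^2$ over an orthonormal basis of $\frk k$ is a continuous invariant endomorphism of $E_u$. Its eigenvalues are $t-2c^2$ on $W$, and $3t$ and $0$ on $U$. As $TS^5$ has no subbundle of rank $3$, we get $t-2c^2\in\{0,3t\}$. So $c$ and $t$ are both nonzero or both zero.

If both are nonzero, take $D=W\oplus\R\nu$, with complement $\ker\mu$. The formula for $F$ shows that $D$ is simple and that $F(a)$ is invertible on it for $a\ne0$.

Suppose that $c=t=0$. If only one of $\mu,\nu$ were nonzero, the images of the $F(a)$ and those of the $F(a)^T$ would span spaces of different dimensions, contradicting \eqref{flip}. So both are nonzero. In suitable linear coordinates, $\omega=\sum dx_i\wedge dy_i$ and the components of the $\frk k$-part $\Omega_{\frk k}$ of $\Omega$ are
$$dx_5\wedge dy_i+dx_i\wedge dy_4,\qquad i=1,2,3.$$
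The continuous invariant $2$-form $\zeta$ associated to $\sum F(a_i)^2$ is $3\,dx_5\wedge dy_4$ at $v$. Hence
$$\omega\wedge\zeta=-\tfrac32\langle\Omega_{\frk k}\wedge\Omega_{\frk k}\rangle$$
at generic points, and so everywhere. The right side is a Chern--Weil form, so it is closed, and it is flip-invariant. Exterior product with $\omega$ is injective on $2$-forms and $3$-forms of the rank $10$ bundle $\ker\lambda$, and $i_Xd\zeta=0$. So $\zeta$ is odd and closed. This contradicts Theorem \ref{odd}.

\medskip
\textbf{Step 3:} From one fiber to a continuous splitting.

The module $D$ is too large to be a composition factor of its complement. So the projector onto $D$ lies in $\mathcal A$, and is a noncommutative polynomial in the $F(a_i)$, for a basis $(a_i)$ of $\frk k$. Evaluate this polynomial at every point of $Q$. Over generic points the result is idempotent and independent of the frame, so by continuity this holds everywhere. We obtain a continuous invariant splitting $E_u=D_u\oplus Z_u$.

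All polynomial relations among the $F(a_i)|_D$ persist by continuity. So each fiber of $D_u$ is a module over the simple algebra $\mathcal A|_D$, isomorphic to $D$ by dimension. The frames realizing these isomorphisms form a continuous invariant reduction to the stabilizer of $F|_{\frk k}$ in $H\times\GL(D)$. By Schur's lemma, this group is an extension of $H$ by the multiplicative group of a real division algebra. It is compact modulo scalars, so $D_u$ has a continuous invariant conformal structure.

In item (2) of Theorem \ref{main}, $\frk k$ is $\frk{so}(m)$, or $\frk{su}(3)$ with $m=6$. Then $Z_u=0$ and we are done. In the other cases $Z_u$ has rank at most one, by Theorem \ref{top}(2) if $m\equiv1\pmod4$, and by the value of $\dim W$ otherwise.

\medskip
\textbf{Step 4:} If $Z_u$ has rank one, the splitting is adapted.

Take for $P$ the orthonormal frame bundle of the bundle $\frk k$. Its curvature is $\operatorname{ad}\Omega_{\frk k}$, so its curvature morphism has image $F(\frk k)$. We have just proved (A1).

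The action of $F$ on the line $Z_u$ is an invariant linear form on $\frk k$, hence zero. Some $F(a)$ is invertible on $D_u$, by Lemma \ref{rep}(3) or Step 2. This is (A3). Consequently $Z_u\oplus Z_s$ is the kernel of $\Omega_{\frk k}$ in $\ker\lambda$, and $D_u\oplus D_s$ is its $\omega$-orthogonal. This gives (A2).

For (A4), include the given section among the tensors of Lemma \ref{orbit}. At a generic point it is a nonzero $\rho(\frk s)$-invariant $2$-form on $D_u$. As an $\frk s$-module, $D_u$ is irreducible or equal to $\R^3\oplus\R$, and the latter has no invariant $2$-form. So $D_u$ is irreducible and the form is nondegenerate. \qed

\section{Proof of the generalization}\label{sec:gen}

We prove Theorem \ref{gen}. Put $k=m-1\ge2$, $\mathcal D=D_u\oplus D_s$ and $\mathcal Z=Z_u\oplus Z_s$. Write accordingly $\omega=\omega_D+\omega_Z$. The form $\omega_Z$ is continuous, invariant, odd and of rank two. By Theorem \ref{odd},
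\begin{equation}\label{notclosed}
d\omega_Z\ne0.
\end{equation}

The polynomial $\Pi(a)=\det F(a)|_{D_u}$ is a continuous invariant section of $\Sym^k(\Ad P)^*$. By Corollary \ref{par} and (A3), it is parallel and nowhere zero. In particular $\ker\Omega=\R X\oplus\mathcal Z$ everywhere. Moreover $\langle\Omega,a\rangle^k=\Pi(a)\,\omega_D^k$, so the Chern--Weil form $\langle\Pi,\Omega^k\rangle$ is $|\Pi|^2\omega_D^k$. Since $\omega_D^k=\omega^k-k\,\omega^{k-1}\wedge\omega_Z$, we get
\begin{equation}\label{coclosed}
\omega^{k-1}\wedge d\omega_Z=0.
\end{equation}

Define the cocycles
$$\chi_D(t,v)=\tfrac1k\log|\det d\phi_t|_{D_u(v)}|,\qquad\chi_Z(t,v)=\log\|d\phi_t|_{Z_u(v)}\|.$$
By (A1), vectors of $D_u$ are stretched by $e^{\chi_D}$, up to a bounded factor. For a point $p$ of period $T$, put $\kappa(p)=\chi_Z(T,p)/\chi_D(T,p)$.

\subsection{Choice of a periodic orbit}

\begin{lem}\label{slow}
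Some periodic orbit has $\kappa>1$.
\end{lem}

\begin{proof}
Suppose not. The conformal structure of $D_u$ defines an invariant line field in $\Sym^2E_u$. At a periodic point, the return map divided by its eigenvalue on this line has bounded powers. By Lemmas \ref{lim}(2) and \ref{spread}, $D_u$ is uniformly smooth along unstable leaves. By (A2), so is $D_s$ along stable leaves.

As $D_s$ is dual to $D_u$, the cocycle $\chi_D$ has bounded distortion along both foliations. So does $\chi_Z$, because the unstable Jacobian is H\"older. Closing up orbit segments by specification gives $\chi_Z\le\chi_D+C$ for $t\geq0$. Hence $\|d\phi_t|_{E_s}\|\le Ce^{-\chi_Z}$.

By Peano's theorem, every point of $S\widetilde M$ is the origin of a $\CC^1$ arc $c:[0,1]\to S\widetilde M$ tangent to $Z_u$ in its unstable leaf. Let $\xi(s)$ and $\eta$ be the forward and backward endpoints of $c(s)$, and fix $\eta'\notin\xi([0,1])$. Flow the rectangle $(\xi(s),\xi(s+\delta);\eta,\eta')$ until $e^{\chi_Z(t,c(s))}=\delta^{-1/2}$. Its two sides at $\phi_tc(s)$ then have length $O(\sqrt\delta)$, and the unstable one is tangent to $\ker\Omega$. By \eqref{rect2},
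$$h(\xi(s),\xi(s+\delta);\eta,\eta')=o(\delta)$$
uniformly in $s$. Summing, $h(\xi(0),\xi(1);\eta,\eta')=0$.

Write $\xi\sim\xi'$ if $h(\xi,\xi';\cdot,\cdot)$ vanishes identically. This is a closed $\pi_1(M)$-invariant relation. By the triangle inequality and continuity, $\xi(0)\sim\xi(1)$. Taking $c(0)$ on the axis of $\gamma$ and applying $\gamma^{-j}$, we find $\gamma^+\sim\gamma^-$. Such pairs are dense, so $h=0$. Then $\Omega=0$ by \eqref{rect2}, contradicting (A3).
\end{proof}

The next proof uses that the product $\CC^\alpha\times\CC^{\alpha-1}\to\CC^{\alpha-1}$ is well defined and continuous for $\alpha>1/2$ \cite[\S2.8]{BCD}. The Leibniz rule then holds for $\CC^\alpha$ forms. H\"older forms are applied to the integrability of invariant distributions in \cite{Sim}.

\begin{lem}\label{fast}
The infimum $\kappa_0$ of $\kappa$ over the periodic orbits is at most $2$.
\end{lem}

\begin{proof}
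Suppose that $\kappa_0>2$, and fix $1/2<\alpha<\alpha'<1-1/\kappa_0$. The cocycle $\chi_D-(1-\alpha')\chi_Z$ has negative mean for every invariant measure, so it tends uniformly to $-\infty$. So does $2\chi_D-\chi_Z$.

Let $\mathcal P_0$ be a smooth hyperplane field close to $\mathcal P=\R X\oplus E_s\oplus D_u$. Then $\mathcal P_t=\phi_t^*\mathcal P_0$ converges to $\mathcal P$. Pullback contracts hyperplanes near $\mathcal P$ by $Ce^{\chi_D-\chi_Z}$, and $\|d\phi_t\|\le Ce^{\chi_Z}$. So, for a fixed large time, it at least halves local $\alpha'$-H\"older constants, up to an additive constant. Thus $\mathcal P_t$ is bounded in $\CC^{\alpha'}$ and converges in $\CC^\alpha$. The Frobenius tensor of $\mathcal P_t$ is the pullback of that of $\mathcal P_0$. Its norm is at most $Ce^{2\chi_D-\chi_Z}$, which tends to $0$.

It follows that $\mathcal P$ is locally defined by a $\CC^\alpha$ form $\theta^+$ with $\theta^+\wedge d\theta^+=0$. Likewise, $\R X\oplus E_u\oplus D_s$ is defined by such a form $\theta^-$. We have $\omega_Z=u\,\theta^+\wedge\theta^-$ with $u\in\CC^\alpha$. So $\Xi=d\omega_Z$ lies in $\CC^{\alpha-1}$ and satisfies
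$$i_X\Xi=0,\qquad\theta^+\wedge\Xi=\theta^-\wedge\Xi=0,\qquad\omega^{k-1}\wedge\Xi=0,$$
the last equation being \eqref{coclosed}.

Pointwise, the first three equations force $\Xi=\mu\wedge\omega_Z$ with $\mu\in\mathcal D^*$, and the last one gives $\mu=0$. The system therefore has a $\CC^\alpha$ left inverse, and $\Xi=0$. This contradicts \eqref{notclosed}.
\end{proof}

The values of $\kappa$ are dense in an interval, because periodic measures are dense in a convex set. So for every $\varepsilon>0$ there is a periodic orbit with $1<\kappa<2+\varepsilon$. At such an orbit we use the notation of \S\ref{sec:per}. The return map contracts $D_s$ by $\tau$ and $Z_s$ by $\tau^\kappa$.

\subsection{Smoothness along the leaves}

\begin{pps}\label{leaf}
The bundles $D_u,Z_u$ and the morphism $F$ are uniformly smooth along unstable leaves. The curvature $\Omega$ is H\"older continuous.
\end{pps}

\begin{proof}
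Fix a periodic point $p$ with $1<\kappa<3$.

\medskip
\textbf{Step 1:} Two leafwise smooth structures.

Let $q$ be the quadratic form on $E_u$, defined up to scale, which has kernel $Z_u$ and induces the conformal structure of $D_u$. Define $q'$ on $E_s$ in the same way, using the dual structure on $D_s$. As $\kappa>1$, Lemma \ref{lim}(2) applies to the return map on $\Sym^2E_u^*$ divided by $\tau^2$. With Lemma \ref{spread}, it shows that $q$ is uniformly smooth along unstable leaves. So is $q'$ along stable leaves. The same then holds for their kernels $Z_u$ and $Z_s$.

\medskip
\textbf{Step 2:} Linearizing the relation between $q$ and $q'$.

Consider the smooth bundle over $\Sigma$ of $m$-planes equipped with a nonnegative quadratic form of rank $k$, up to scale. The pair $(E_u,q)$ lifts each unstable plaque to this bundle. For $s\in L'$, write the plaque of $f^js$ as $y=Y_j(x)$, and its lift as a graph $z_j$ over the lift of $L$.

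The normal eigenvalues at $p$ have modulus at most $\tau$ for the position and the plane, $\tau^{\kappa-1}$ for the kernel, and $1$ for the conformal structure on the quotient. So the first three components of $z_j(0)$ have rate at most $\varepsilon=\max(\tau,\tau^{\kappa-1})$. The fourth is a smooth function of these, being determined by $q'|_{L'}$. By Lemma \ref{exp}(3), $(z_j)$ has rate at most $\varepsilon$.

Since $1<\kappa<3$, we have $\varepsilon^2<\tau^{\kappa-1}$. Let $\mathcal V$ be spanned by the real and imaginary parts of all coefficients of $(z_j)$ with $|\mu|\ge\tau^{\kappa-1}$, as $s$ varies. An element of $\mathcal V$ is a smooth variation $(\dot Y,d\dot Y,\dot q)$ along $L$. For the position alone we have $\nu=\tau$, and $\tau^{\kappa-1}>\tau^2$. So Lemma \ref{exp}(2) gives
\begin{equation}\label{Y}
\dot Y(0)=0\ \Longrightarrow\ \dot Y=0.
\end{equation}

Fix $x\in L$. A disc $\CC^2$-close to $L$ meets the stable plaque of $x$ in a point $w$. There $\omega$ identifies its tangent space with $E_s|_w^*$, so $q'_w$ determines in it a hyperplane with a conformal structure. If the disc carries a quadratic form, normalized smoothly, let $\Phi_x$ be the trace-free part of its restriction to this hyperplane.

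By the definition of $q'$, we have $\Phi_x(z_j)=0$. By Step 1, $\Phi_x(z)=d\Phi_x(z)+O(\|z\|_{\CC^2}^2)$. So $d\Phi_x(z_j)$ has rate at most $\varepsilon^2$, and $d\Phi_x$ vanishes on $\mathcal V$. For a variation with $\dot Y=0$, this says that
\begin{equation}\label{conf}
\dot q|_{D_u(x)}\ \text{is proportional to}\ q|_{D_u(x)}\quad\text{for all }x\in L.
\end{equation}

\medskip
\textbf{Step 3:} A dichotomy.

Choose a smooth coframe $(\vartheta',\vartheta'')$ on $L$, with values in $\R^k\oplus\R$, such that $q=|\vartheta'|^2$. As the rank is fixed, a variation has the form
$$\dot q=S(\vartheta',\vartheta')+2\vartheta''\langle b,\vartheta'\rangle,$$
with $S$ and $b$ smooth. The vector $b$ measures the variation of the kernel.

Suppose first that some element of $\mathcal V$ has $\dot Y(0)=0$ and $b(0)\ne0$. Write $D_u=\{\vartheta''=\langle\theta,\vartheta'\rangle\}$. By \eqref{Y} and \eqref{conf}, the matrix $S+b\theta^T+\theta b^T$ is scalar at every point of $L$. For $b\neq0$ and $k\ge2$, the trace-free part of $b\theta^T+\theta b^T$ is an injective linear function of $\theta$. So $D_u$ is smooth along $L$ near $p$.

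Otherwise, there is a linear map $\Lambda$ with $b(0)=\Lambda\dot Y(0)$ on $\mathcal V$. View $Z_u|_{L'}$ as a line field in $T\Sigma/E_s$. By the expansions of the $z_j(0)$, the map $\Lambda$ defines a smooth line field $\ell$ on $L'$ such that
$$\operatorname{dist}\big(Z_u(f^js),\ell(f^js)\big)=o(\tau^{(\kappa-1)j})\quad\text{for all }s\in L'.$$
The image of $D_u$ in $T\Sigma/E_s$ is the annihilator of $Z_s$, so it is smooth along $L'$. The lines transverse to it form an affine bundle, which $f^{-j}$ expands by $O(\tau^{-(\kappa-1)j})$. Hence the pullbacks of $\ell$ converge pointwise to $Z_u$. By Lemma \ref{lim}(1), this line field is smooth along $L'$, and so is its annihilator $D_s$. By (A2), $D_u$ is smooth along the unstable plaque of $\iota p$.

In both cases, Lemma \ref{spread} shows that $D_u$ is uniformly smooth along unstable leaves.

\medskip
\textbf{Step 4:} The curvature.

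The flow is bounded on $\Hom(\Ad P,\End D_u)$. By Lemmas \ref{lim}(2) and \ref{spread}, $F$ is uniformly smooth along unstable leaves. In the same way, its transpose on $E_s$ is uniformly smooth along stable leaves. As $E_u$ and $E_s$ are H\"older, $\Omega$ is H\"older along both foliations and along the flow, hence on $SM$.
\end{proof}

\subsection{Smoothness of the connection}

\begin{pps}\label{smooth}
The connection $\Theta$ is smooth.
\end{pps}

\begin{proof}
Let $\alpha\in(0,1)$ be a H\"older exponent of $\Omega$, and choose $p$ with $1<\kappa<2+2\alpha$. Compose the return map of $P|_\Sigma$ with a right translation to obtain a map $\hat f$ fixing a point $\hat p$ over $p$. Let $\hat L$ and $\hat L'$ be the horizontal lifts of $L$ and $L'$ through $\hat p$.

For $\hat s\in\hat L'$ over $s$, the horizontal lift through $\hat f^j\hat s$ of the plaque $y=Y_j(x)$ is a graph $z_j$ over $\hat L$. These graphs are uniformly smooth. Since $\Theta$ is Lipschitz, $(z_j)$ and $(Y_j)$ have the same rate, say $\varepsilon$. By Lemma \ref{exp}(3), applied to $(Y_j)$, we have $\varepsilon\le\tau$. If $s$ lies on the fast stable curve of $p$, which is tangent to $Z_s$, then $\varepsilon\le\max(\tau^\kappa,\tau^2)$.

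The form $\Theta$ vanishes on $\hat L$ and on the graph of $z_j$, and $d\Theta$ is $\alpha$-H\"older. Stokes' formula on the strip between them, over the segment $[0,x]$, gives
$$\Theta(z_j(x))-\Theta(z_j(0))=\int_0^x\Omega(\cdot,Y_j)+O\big(\|z_j\|_{\CC^1}^{1+\alpha}\big).$$
Here $z_j$ and $Y_j$ are regarded as vector fields along $\hat L$ and $L$. Thus every coefficient $e$ with $|\mu|>\varepsilon^{1+\alpha}$, with projection $\dot Y$ to $T\Sigma$, satisfies
$$\Theta(e(x))=\Theta(e(0))+\int_0^x\Omega(\cdot,\dot Y).$$
On $TL$ we have $\langle\Omega(\cdot,\dot Y),a\rangle=\omega(F(a)\cdot,\dot Y)$, which is smooth by Proposition \ref{leaf}. So $\Theta(e)$ is smooth along $\hat L$.

This applies to all coefficients with $|\mu|=\tau$. As $s$ varies, their values $\dot Y(0)$ span $D_s(p)$ over $\mathbb C$, because $f|_{L'}$ acts linearly on the slow coordinates of its normal form. For $s\neq p$ on the fast curve, the choice of $\kappa$ gives $\tau^\kappa>\varepsilon^{1+\alpha}$. So it also applies to a coefficient with $|\mu|=\tau^\kappa$ whose value $\dot Y(0)$ spans $Z_s(p)$.

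The real and imaginary parts of these smooth fields, together with $T\hat L$, the flow and the vertical directions, span $TP$ along $\hat L$ near $\hat p$. Hence $\Theta$, as a section of the bundle of connections, is smooth along an open piece of an unstable leaf. By Lemma \ref{spread}, it is uniformly smooth along all unstable leaves. The same argument applies to stable leaves, and Journ\'e's theorem concludes.
\end{proof}

\subsection{End of the proof}

By Proposition \ref{smooth}, the bundle $\mathcal Z=\ker\Omega\cap\ker\lambda$ is smooth. So are $\mathcal D$ and the invariant $3$-form $\Xi=d\omega_Z$.

At a periodic point, the bundles $D_u,D_s,Z_u,Z_s$ have weights $1,-1,\kappa,-\kappa$, and only components of $\Xi$ of total weight zero can be nonzero. As $Z_u$ and $Z_s$ are lines, these can only be the component $\Xi_u$ on $\Lambda^2D_u\otimes Z_s$ and the component $\Xi_s$ on $\Lambda^2D_s\otimes Z_u$, and then $\kappa=2$. Periodic points are dense, so $\Xi=\Xi_u+\Xi_s$ everywhere.

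The flip exchanges $\Xi_u$ and $-\Xi_s$, so both are nonzero by \eqref{notclosed}. By (A4) and transitivity, both are nondegenerate on an open dense set $\mathcal U$.

On $\mathcal U$, consider the Pfaffian of $i_z\Xi|_{\mathcal D}$ for $z\in\mathcal Z$. It is a smooth field of binary forms, whose roots are exactly the lines $Z_u$ and $Z_s$, each with multiplicity $k/2$. These lines are therefore smooth on $\mathcal U$. The kernels of the corresponding $2$-forms on $\mathcal D$ are $D_u$ and $D_s$, which are then smooth as well.

So $E_u$ and $E_s$ are smooth on $\mathcal U$. By Lemma \ref{spread} and Journ\'e's theorem, they are smooth on $SM$. By Theorem \ref{known}(2), $M$ is locally symmetric. Its positive Lyapunov exponents are proportional to $(1,\dots,1,2)$, so it is complex hyperbolic. \qed

\begin{thebibliography}{CLMS24}

\bibitem[BCD11]{BCD} H. Bahouri, J.-Y. Chemin, R. Danchin, \emph{Fourier analysis and nonlinear partial differential equations}, Springer, 2011.

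\bibitem[Bea25]{Bea} L.-B. Beaufort, \emph{On Kanai's conjecture for frame flows over negatively curved manifolds}, arXiv preprint, 2025.

\bibitem[BFL92]{BFL} Y. Benoist, P. Foulon, F. Labourie, \emph{Flots d'Anosov \`a distributions stable et instable diff\'erentiables}, J. Amer. Math. Soc. 5 (1992).

\bibitem[BCG95]{BCG} G. Besson, G. Courtois, S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995).

\bibitem[Bri75]{Bri} M. Brin, \emph{The topology of group extensions of C-systems}, Mat. Zametki 18 (1975).

\bibitem[But17]{But2} C. Butler, \emph{Characterizing symmetric spaces by their Lyapunov spectra}, arXiv:1709.08066.

\bibitem[But18]{But1} C. Butler, \emph{Rigidity of equality of Lyapunov exponents for geodesic flows}, J. Differential Geom. 109 (2018).

\bibitem[\v CC06]{CC} M. \v Cadek, M. Crabb, \emph{$G$-structures on spheres}, Proc. London Math. Soc. 93 (2006).

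\bibitem[CLMS24]{CLMS} M. Ceki\'c, T. Lefeuvre, A. Moroianu, U. Semmelmann, \emph{On the ergodicity of the frame flow on even-dimensional manifolds}, Invent. Math. 238 (2024).

\bibitem[CNS21]{CNS} C. Connell, T. Nguyen, R. Spatzier, \emph{Carnot metrics, dynamics and local rigidity}, arXiv:2104.11990.

\bibitem[FH19]{FH} T. Fisher, B. Hasselblatt, \emph{Hyperbolic flows}, EMS, 2019.

\bibitem[GRH26]{GRH} A. Gogolev, F. Rodriguez Hertz, \emph{Symplecto-rigidity and bootstrap for Anosov symplectomorphisms and contact Anosov flows}, arXiv:2609.10769.

\bibitem[Ham95]{Ham} U. Hamenst\"adt, \emph{Invariant two-forms for geodesic flows}, Math. Ann. 301 (1995).

\bibitem[Jou88]{Jou} J.-L. Journ\'e, \emph{A regularity lemma for functions of several variables}, Rev. Mat. Iberoamericana 4 (1988).

\bibitem[Kan93]{Kan} M. Kanai, \emph{Differential-geometric studies on dynamics of geodesic and frame flows}, Japan. J. Math. 19 (1993).

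\bibitem[Lef23]{Lef} T. Lefeuvre, \emph{Isometric extensions of Anosov flows via microlocal analysis}, Comm. Math. Phys. 399 (2023).

\bibitem[Leo71]{Leo} P. Leonard, \emph{$G$-structures on spheres}, Trans. Amer. Math. Soc. 157 (1971).

\bibitem[MT91]{MT} M. Mimura, H. Toda, \emph{Topology of Lie groups, I and II}, Amer. Math. Soc., 1991.

\bibitem[Ope26]{OAI} OpenAI, \emph{Entropy equality and local symmetry in negative curvature}, preprint, 2026, github.com/openai/math.

\bibitem[Sad05]{Sad} V. Sadovskaya, \emph{On uniformly quasiconformal Anosov systems}, Math. Res. Lett. 12 (2005).

\bibitem[Sig72]{Sig} K. Sigmund, \emph{On the space of invariant measures for hyperbolic flows}, Amer. J. Math. 94 (1972).

\bibitem[Sim09]{Sim} S. Simi\'c, \emph{H\"older forms and integrability of invariant distributions}, Discrete Contin. Dyn. Syst. 25 (2009).

\bibitem[Ste51]{Ste} N. Steenrod, \emph{The topology of fibre bundles}, Princeton University Press, 1951.

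\bibitem[Tsu18]{Tsu} M. Tsujii, \emph{Exponential mixing for generic volume-preserving Anosov flows in dimension three}, J. Math. Soc. Japan 70 (2018).

\bibitem[Yue96]{Yue} C. Yue, \emph{Quasiconformality in the geodesic flow of negatively curved manifolds}, Geom. Funct. Anal. 6 (1996).

\bibitem[ZZ26]{ZZ} H. Zhang, S. Zhang, \emph{Pinching and tensorial rigidity for ergodicity of frame flows}, arXiv:2608.09600.

\bibitem[Zim84]{Zim} R. Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
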